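# Malle's exponent for all nilpotent groups, and nilpotent extensions with prescribed inertia

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a transitive nilpotent permutation group and $k$ a number field. We prove that the number of $G$-extensions of $k$ with discriminant of norm at most $X$ is $X^{1/a(G)}(\log X)^{O(1)}$, where $1/a(G)$ is the exponent predicted by Malle. The new part is the lower bound. It follows from a theorem that realizes a nilpotent group with any given generators as inertia generators and with no other ramification. We also deduce that every finite 2-group is the Galois group of an unramified extension of a real quadratic field, and we answer a question of König, Neftin and Sonn for all nilpotent groups.

## 1. Introduction

Throughout, $k$ is a number field with absolute Galois group $\Gamma$. For each place $v$ we fix a decomposition group $D_v\subset\Gamma$ with inertia group $I_v$. The norm of a prime $q$ is $Nq$. Homomorphisms of profinite groups are continuous, and $G$ is a nontrivial finite group.

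### 1.1. Counting fields

Let $G\le S_n$ be transitive. Let $N_k(G;X)$ count the degree $n$ extensions $K/k$ in $\bar k$ whose Galois closure has group $G$, as a permutation group, and whose relative discriminant has norm at most $X$. Put
$$\operatorname{ind}(g)=n-\#\{\text{orbits of }g\},\qquad a(G)=\min_{g\ne1}\operatorname{ind}(g).$$
Malle [Ma] conjectured that $X^{1/a(G)}\ll N_k(G;X)\ll_\varepsilon X^{1/a(G)+\varepsilon}$. In particular he predicted the exponent:
$$\lim_{X\to\infty}\frac{\log N_k(G;X)}{\log X}=\frac1{a(G)}.\tag{1}$$

For nilpotent $G$ the following was known.

* Klüners and Malle [KM] proved (1) for the regular representation.
* Alberts [A1] proved the upper bound for every representation. Klüners [Kl] sharpened it to $N_k(G;X)\ll X^{1/a(G)}(\log X)^{C}$ for some $C=C(k,G)$.
* The lower bound holds when an element of minimal index lies in an abelian normal subgroup (Alberts [A2], Alberts–O'Dorney [AO]). For many such groups there are asymptotic formulas, due to Koymans–Pagano [KP], Alberts–Lemke Oliver–Wang–Wood [ALWW] and Alberts–Bucur [AB].
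* The dihedral group of order 16 in degree 8 lies outside that class. Its lower bound over $\mathbb Q$ was proved very recently by Alberts, Grundman, Mandal, Slamen and Tucker [AGMST].

The condition on abelian normal subgroups is a real restriction. Let $G$ be any $p$-group, let $g$ be any noncentral element of order $p$, and let $G$ act on the cosets of $\langle g\rangle$. The elements of minimal index are then exactly the generators of the conjugates of $\langle g\rangle$. To my knowledge, (1) was open for general nilpotent groups.

**Theorem A.** *For every number field $k$ and every transitive nilpotent group $G\le S_n$,*
$$N_k(G;X)\gg_{k,G}\frac{X^{1/a(G)}}{(\log X)^{|G|}}\qquad(X\to\infty).$$
*Hence, by Klüners's upper bound, $N_k(G;X)=X^{1/a(G)}(\log X)^{O(1)}$, and (1) holds.*

This settles the exponent for all nilpotent groups. I do not remove the logarithm, so the literal inequality $X^{1/a(G)}\ll N_k(G;X)$ is not proved here.

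### 1.2. Prescribed inertia

The methods of Scholz–Reichardt and Shafarevich add ramified primes as they climb a central series. The inertia groups of these primes lie in successively deeper terms of the series. Our main tool avoids such primes.

**Theorem B.** *Let $G$ be nilpotent with generators $g_1,\dots,g_r$, and let $T$ be a finite set of places of $k$. There are an integer $M$ and a finite set of places $\Sigma\supset T$, containing the infinite places and the primes dividing $|G|$, with the following property.*

*Let $Q_1,\dots,Q_r$ be any disjoint sets of $M$ primes outside $\Sigma$, with $Nq\equiv1\pmod{\operatorname{ord}g_i}$ for $q\in Q_i$. Then there are subsets $B_i\subset Q_i$ of size $|G|$ and a surjection $\rho:\Gamma\to G$ such that*

1. *$\rho$ is unramified outside $B_1\cup\dots\cup B_r$, and $\rho(D_v)=1$ for $v\in\Sigma$;*
2. *$\rho(I_q)=\rho(D_q)=\langle g_i\rangle$ for every $q\in B_i$.*

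Over $\mathbb Q$, inertia groups generate the Galois group. So a conjugation-stable family of nontrivial cyclic subgroups of a nilpotent group $G$ is the family of nontrivial inertia groups of a tame $G$-extension of $\mathbb Q$ if and only if it generates $G$.

### 1.3. Unramified extensions of fields of small degree

It is conjectured that every finite group is the Galois group of an unramified extension of a quadratic field; see [KNS, Question 1]. For abelian 2-groups this follows, for example, from Smith's work [Sm]. For a general $p$-group, Kim [Ki] obtained a base field of degree $\exp(G)$, improving on Nomura [No].

Let $\operatorname{ge}(G)$ be the least $e$ such that $G$ is generated by elements of order dividing $e$. König, Neftin and Sonn [KNS, Question 2 and Lemma 2.1] ask whether $\mathbb Q$ always has a tame $G$-extension with all ramification indices dividing $\operatorname{ge}(G)$. König [Kö] refined Kim's bound. He answered this question for nilpotent groups whose class is at most the least prime divisor of $|G|$, and for certain direct and wreath products.

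Below, "unramified" includes the infinite places.

**Theorem C.**

(a) *If $G$ is a $p$-group, then infinitely many cyclic extensions $K/k$ of degree $p$ have an unramified $G$-extension. In particular, every finite 2-group is the Galois group of an unramified extension of infinitely many real quadratic fields. For nilpotent $G$ the same holds with $K/k$ cyclic of degree $\prod_{p\mid |G|}p$.*

(b) *The question of König, Neftin and Sonn has a positive answer for every nilpotent group $G$. Moreover, there is an $M'=M'(G)$ such that every cyclic extension of $\mathbb Q$ of degree $\operatorname{ge}(G)$ with at least $M'$ totally ramified primes has an unramified $G$-extension.*

By (b), a 2-group generated by involutions is an unramified Galois group over 100% of quadratic fields.

### 1.4. Few ramified primes

Let $d(G)$ be the minimal number of generators of $G$. A nilpotent group is expected to be realizable over $\mathbb Q$ with $d(G)$ ramified primes. This is known for semiabelian nilpotent groups [KiNS]. For $p$-groups of class $c$ with $p$ odd, Plans [Pl] gave the bound $d(G)+\sum_{i=2}^{c-1}d(\gamma_iG/\gamma_{i+1}G)$, which can be of order $d(G)^{c-1}$. For 2-groups, Schmid [Sc] gave a bound polynomial in $d(G)$, with the polynomial depending on the 2-class. We obtain a linear bound.

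**Theorem D.** *Put $\beta(c)=\prod_{j=1}^c(j^2+1)$. Over every number field, a nilpotent group $G$ of class $c$ is the Galois group of a tame extension with at most $\beta(c)\,d(G)$ ramified places.*

### 1.5. The method and its sources

The strategy resembles that of Ozaki [Oz], who reduces an existence problem for unramified $p$-extensions to pure group theory. In his §6 he covers $G$ by a Galois group with restricted ramification, whose Schur multiplier vanishes by a theorem of Fröhlich. He then realizes a much larger quotient than he needs. The obstruction carried by the units dies on passing down to a smaller quotient.

Ozaki realizes the larger group by changing the base field, which a counting problem does not allow. We keep $k$ fixed and enlarge the set of primes instead. The obstructions coming from units, ideal classes and bad places become a bounded number of words in a free pro-$p$ group (§2). Ramsey's theorem then finds a quotient in which these words die and all the local relations hold (§3).

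The presentation in §2 is essentially Koch's [Ko]. Shrinking a large group to kill obstructions also underlies Shafarevich's theorem [NSW, §9.6]. Ramsey-type arguments on products of sets of primes appear in [Sm].

## 2. Reduction to group theory

Fix a prime $p$. Write $H(p)$ for the maximal pro-$p$ quotient of a profinite group $H$. Let $S_p$ be the set of places above $p$ and $\infty$. For finite $S\supset S_p$, let $\Gamma_S$ be the Galois group of the maximal extension of $k$ unramified outside $S$.

We use three standard facts [NSW, Chapters VII–IX].

**(F1)** The groups $H^1(\Gamma_S,\mathbb F_p)$ and $H^1(\Gamma_S,\mu_p)$ are finite, and each $D_v(p)$ is finitely generated. For $q\nmid p$ there is a pro-$p$ presentation
$$D_q(p)=\langle\sigma_q,\tau_q\mid\sigma_q\tau_q\sigma_q^{-1}=\tau_q^{Nq}\rangle,$$
where $\tau_q$ generates the image of $I_q$. If $Nq\not\equiv1\pmod p$, then $\tau_q=1$.

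**(F2)** An element of $k^\times$ that is a $p$-th power in every completion is a $p$-th power in $k$.

**(F3)** (Poitou–Tate.) The kernel of $H^2(\Gamma_S,\mathbb F_p)\to\bigoplus_{v\in S}H^2(D_v,\mathbb F_p)$ is dual to the kernel of $H^1(\Gamma_S,\mu_p)\to\bigoplus_{v\in S}H^1(D_v,\mu_p)$. The images of $H^1(\Gamma_S,\mathbb F_p)$ and $H^1(\Gamma_S,\mu_p)$ are exact annihilators under the sum of the local pairings over $S$. At a prime $q\nmid p$, unramified classes pair trivially.

Call a finite set $\Sigma\supset S_p$ *$p$-large* if the map $H^1(\Gamma_{S_p},\mu_p)\to\bigoplus_{v\in\Sigma}H^1(D_v,\mu_p)$ is injective. Such sets exist by (F1) and (F2), and their finite supersets are again $p$-large. For $p$-large $\Sigma$ and finite $S\supset\Sigma$ we have:

$(*)$ *A class in $H^1(\Gamma_S,\mu_p)$ that is trivial at $\Sigma$ and unramified at $S\setminus\Sigma$ is zero.*

Indeed, such a class is unramified outside $S_p$, so it comes from $H^1(\Gamma_{S_p},\mu_p)$.

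For a finite set $Q$, let $F(Q)$ be the free pro-$p$ group on generators $x_q$, $q\in Q$.

**Proposition 1.** *Let $\Sigma$ be $p$-large and put $t=\sum_{v\in\Sigma}d(D_v(p))$. For every finite set $Q$ of primes outside $\Sigma$ there are elements $w_1,\dots,w_t$ and $y_q$ $(q\in Q)$ of $F(Q)$ with the following property.*

*Let $\varphi:F(Q)\to P$ be a surjection onto a finite $p$-group such that*
$$\varphi(w_j)=1,\qquad[\varphi(x_q),\varphi(y_q)]=1,\qquad\varphi(x_q)^{Nq-1}=1\tag{2}$$
*for all $j$ and $q$. Then there is a surjection $\rho:\Gamma\to P$, unramified outside $Q$ and trivial on $D_v$ for $v\in\Sigma$, with*
$$\rho(I_q)=\langle\varphi(x_q)\rangle,\qquad\rho(D_q)=\langle\varphi(x_q),\varphi(y_q)\rangle\qquad(q\in Q).$$

What matters is that $t$ does not depend on $Q$. We will need no information about the words themselves.

*Proof.* Put $S=\Sigma\cup Q$ and $Q'=\{q\in Q:Nq\equiv1\bmod p\}$.

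*Generators.* Let $q\in Q'$. We claim that some character in $H^1(\Gamma_{\Sigma\cup\{q\}},\mathbb F_p)$ is ramified at $q$. Suppose not. Choose a nonzero unramified class $u\in H^1(D_q,\mu_p)$, which exists because $p\mid Nq-1$. The tuple equal to $u$ at $q$ and to $0$ on $\Sigma$ annihilates all these characters. By (F3) it comes from $H^1(\Gamma_{\Sigma\cup\{q\}},\mu_p)$, contradicting $(*)$.

Let $d=d(\Gamma_\Sigma(p))$. The claim gives $d(\Gamma_S(p))\ge d+|Q'|$. On the other hand, $\Gamma_\Sigma(p)$ is the quotient of $\Gamma_S(p)$ by the closed normal subgroup generated by the images of the $\tau_q$, $q\in Q'$. These images, with lifts of $d$ generators of $\Gamma_\Sigma(p)$, generate $\Gamma_S(p)$ modulo its Frattini subgroup. They therefore form a minimal generating set.

Let $F$ be free pro-$p$ on $z_1,\dots,z_d$ and $x_q$ $(q\in Q')$. Let $\pi:F\to\Gamma_S(p)$ be the resulting surjection, with $x_q$ mapping to the image of $\tau_q$. By minimality, $R=\ker\pi$ lies in the Frattini subgroup of $F$. For $q\in Q\setminus Q'$ we read $x_q$ as $1$ in $F$.

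*Relations.* For each $v\in S$ choose a surjection $\pi_v:F_v\to D_v(p)$ from a free pro-$p$ group. For $v\in\Sigma$ take $F_v$ of rank $d(D_v(p))$. For $q\in Q$ take $F_q$ free on $\sigma,\tau$, mapping to $\sigma_q,\tau_q$. Lift the composite $F_v\to D_v(p)\to\Gamma_S(p)$ to a homomorphism $\lambda_v:F_v\to F$, with $\lambda_q(\tau)=x_q$ for $q\in Q$.

Let $R'\subset R$ be the closed normal subgroup of $F$ generated by all the $\lambda_v(\ker\pi_v)$. We show that $R'=R$.

If not, then since $F$ is pro-$p$ it has a closed normal subgroup $R''$ with $R'\subset R''\subset R$ and $[R:R'']=p$. This gives a central extension
$$1\to\mathbb F_p\to F/R''\to\Gamma_S(p)\to1.$$
For each $v\in S$, the map $\lambda_v$ induces a lift of $D_v\to\Gamma_S(p)$ to $F/R''$. So the class of the extension, inflated to $H^2(\Gamma_S,\mathbb F_p)$, is trivial at every $v\in S$. By (F3) and $(*)$ it is zero.

Hence $\Gamma_S\to\Gamma_S(p)$ lifts to $F/R''$. The lift factors through $\Gamma_S(p)$, so the extension splits. This is impossible, because its kernel lies in the Frattini subgroup of $F/R''$. Thus $R'=R$.

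*The words.* Map $F\to F(Q)$ by $z_i\mapsto1$ and $x_q\mapsto x_q$ for $q\in Q'$. Let $w_1,\dots,w_t$ be the images of the elements $\lambda_v(f)$, where $v\in\Sigma$ and $f$ runs through a basis of $F_v$. Let $y_q$ be the image of $\lambda_q(\sigma)$.

Suppose $\varphi$ satisfies (2). The last condition forces $\varphi(x_q)=1$ for $q\notin Q'$. So the composite $F\to F(Q)\to P$ is onto and sends $x_q$ to $\varphi(x_q)$ for all $q\in Q$. It kills $\lambda_v(F_v)$ for $v\in\Sigma$. By (2) and (F1), it kills $\lambda_q(\ker\pi_q)$ for $q\in Q$. It therefore factors through $\Gamma_S(p)$, and the resulting $\rho$ has the stated properties. ∎

## 3. The Ramsey argument and Theorem B

Let $Q=Q_1\sqcup\dots\sqcup Q_r$ be finite and totally ordered, with $Q_1<\dots<Q_r$. The *profile* of $U\subset Q$ is the tuple $(|U\cap Q_i|)_i$.

Suppose the subsets of $Q$ of size at most $h$ are coloured. Call $B\subset Q$ *homogeneous* if any two of its subsets of size at most $h$ with the same profile have the same colour. Write $B_i=B\cap Q_i$. The product Ramsey theorem [GRS, §5.1], applied to each of the finitely many profiles in turn, gives:

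**(R)** *Given $r$, $b$, $h$ and a bound on the number of colours, there is an $M$ such that, if all $|Q_i|\ge M$, there is a homogeneous $B$ with all $|B_i|=b$.*

Let $P$ be a nontrivial finite $p$-group and $g_1,\dots,g_r\in P$. For $U\subset Q$ define $\varphi_U:F(Q)\to P$ by
$$\varphi_U(x_q)=\begin{cases}g_i&\text{if }q\in U\cap Q_i,\\1&\text{if }q\notin U.\end{cases}$$

**Lemma 2.** *Let $b$ be a positive multiple of $|P|$. Let $w_1,\dots,w_t$ and $y_q$ $(q\in Q)$ be arbitrary elements of $F(Q)$. There is a colouring of the subsets of $Q$ of size at most $b$, with the number of colours bounded in terms of $b$ and $t$, such that every homogeneous $B$ with all $|B_i|=b$ satisfies*
$$\varphi_B(w_j)=1\quad(1\le j\le t),\qquad\varphi_B(y_q)\in\langle g_i\rangle\quad(q\in B_i).$$

*Proof.* Put $m=|P|$. The augmentation ideal $J$ of $\mathbb F_p[P]$ is nilpotent and has dimension $m-1$, so $J^m=0$. Since $(1+X)^b=(1+X^m)^{b/m}$ in $\mathbb F_p[X]$,
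$$\binom bs\equiv0\pmod p\qquad(0<s<m).\tag{3}$$

For $w\in F(Q)$ and $V\subset Q$ put
$$\Delta_V(w)=\sum_{U\subset V}(-1)^{|V\setminus U|}\varphi_U(w)\in\mathbb F_p[P].$$
Then $\Delta_\emptyset(w)=1$. By Möbius inversion, these are the unique elements satisfying
$$\varphi_U(w)=\sum_{V\subset U}\Delta_V(w)\qquad\text{for all }U\subset Q.\tag{4}$$

We claim that
$$\Delta_V(w)=0\qquad\text{if }|V|\ge m.\tag{5}$$
There are finitely many maps $\varphi_U$, each with open kernel. So we may assume that $w$ is a finite word $\prod_l x_{q_l}^{\epsilon_l}$. Then
$$\varphi_U(w)=\prod_l\bigl(1+\mathbf 1_U(q_l)\,u_l\bigr),\qquad\text{where }u_l=\varphi_Q(x_{q_l})^{\epsilon_l}-1\in J.$$
Expand the product and group the terms by the set $V$ of letters $q_l$ that they use. By the uniqueness in (4), $\Delta_V(w)$ is a sum of products of at least $|V|$ of the $u_l$. So it lies in $J^{|V|}$, which proves (5).

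*The colouring.* Colour a set $U$ of size at most $b$ by the following data:

* the values $\Delta_U(w_j)$ for $1\le j\le t$;
* the values $\Delta_V(y_q)$ for all $q\in U$ and $V\subset U$, where $q$ and $V$ are named by their positions in the ordered set $U$.

The number of colours is bounded in terms of $b$ and $t$. Let $B$ be homogeneous with all $|B_i|=b$.

*The words $w_j$.* Fix a profile $(s_i)$ with $0<\sum s_i<m$. All $V\subset B$ with this profile have the same value $\Delta_V(w_j)$. Their number is $\prod_i\binom b{s_i}$, which is divisible by $p$ by (3). So (4) and (5) give $\varphi_B(w_j)=\Delta_\emptyset(w_j)=1$.

*The words $y_q$.* Let $q\in B_i$. By (4),
$$\varphi_B(y_q)=\sum_{V\subset B_i}\ \sum_{W\subset B\setminus B_i}\Delta_{V\cup W}(y_q).$$
Fix $V$, and fix a nonzero profile for $W$ with $|V|+|W|<m$. If $W$ and $W'$ have this profile, then $\{q\}\cup V\cup W$ and $\{q\}\cup V\cup W'$ have the same profile and size at most $m\le b$. So they have the same colour. The order-preserving bijection between them fixes $\{q\}\cup V$ pointwise and carries $W$ to $W'$. Hence $\Delta_{V\cup W}(y_q)=\Delta_{V\cup W'}(y_q)$.

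By (3), the number of sets $W$ with this profile is divisible by $p$. Together with (5), this leaves only the terms with $W=\emptyset$:
$$\varphi_B(y_q)=\sum_{V\subset B_i}\Delta_V(y_q)=\varphi_{B_i}(y_q)\in\langle g_i\rangle.\qquad∎$$

**Proof of Theorem B.** Write $G=\prod_pG_p$ as the product of its nontrivial Sylow subgroups, and write $g_i=(g_{i,p})_p$. Put $b=|G|$. Choose $\Sigma\supset T$ that is $p$-large for every $p\mid b$.

Let $Q=\bigsqcup Q_i$ be as in the theorem. For each $p\mid b$, Proposition 1 gives words $w_j$ and $y_q$. Lemma 2, applied to these words and to $g_{1,p},\dots,g_{r,p}\in G_p$, gives a colouring. Take the common refinement of these colourings. Its number of colours is bounded independently of $Q$. So (R) gives an $M$, depending only on $k,\Sigma,G,r$, for which there is a homogeneous $B$ with all $|B_i|=b$.

For each $p$, the map $\varphi_B:F(Q)\to G_p$ is onto. We check (2). The $w_j$ are killed by Lemma 2. If $q\notin B$, then $\varphi_B(x_q)=1$. If $q\in B_i$, then $\varphi_B(x_q)=g_{i,p}$. This element commutes with $\varphi_B(y_q)\in\langle g_{i,p}\rangle$, and its order divides $Nq-1$.

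Proposition 1 now gives surjections $\rho_p:\Gamma\to G_p$. They are unramified outside $B$, trivial on $D_v$ for $v\in\Sigma$, and satisfy $\rho_p(I_q)=\rho_p(D_q)=\langle g_{i,p}\rangle$ for $q\in B_i$. Every subgroup of $G$ is the product of its projections to the $G_p$. Hence $\rho=(\rho_p)_p$ is onto and has both required properties. ∎

## 4. Counting: proof of Theorem A

Theorem B applies to *every* choice of $Q_1$. This forces a positive proportion of the possible sets $B_1$ to occur.

Keep the notation of Theorem B and put $b=|G|$. Fix admissible sets $Q_2,\dots,Q_r$, and let $Q^*$ be their union. Let $\mathcal P(Y)$ be the set of primes $q\notin\Sigma\cup Q^*$ with $Nq\le Y$ and $Nq\equiv1\pmod{\operatorname{ord}g_1}$.

Call a $b$-element set $B_1\subset\mathcal P(Y)$ *good* if it occurs in the conclusion of Theorem B, for some subsets $B_i\subset Q_i$ $(i\ge2)$ and some $\rho$.

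**Lemma 3.** *For large $Y$, the number of good sets is $\gg(Y/\log Y)^b$.*

*Proof.* By Chebotarev's theorem, $Z=|\mathcal P(Y)|\gg Y/\log Y$. Every $M$-element subset of $\mathcal P(Y)$ contains a good set. Each good set lies in $\binom{Z-b}{M-b}$ such subsets. So the number of good sets is at least
$$\binom ZM\Big/\binom{Z-b}{M-b}=\binom Zb\Big/\binom Mb\gg Z^b.\qquad∎$$

**Proof of Theorem A.** Put $a=a(G)$. Choose generators $g_1,\dots,g_r$ of $G$ with $\operatorname{ind}(g_1)=a$.

For each good set $B_1$ choose a corresponding $\rho$. Let $K$ be the fixed field of the preimage under $\rho$ of a point stabilizer. Then $K/k$ has degree $n$, and its Galois closure has group $G\le S_n$.

The ramified primes lie outside $\Sigma$, so they are tame. At a tame prime with inertia generator $g$, the exponent of the discriminant is $\operatorname{ind}(g)$. Therefore
$$\operatorname{disc}(K/k)=\mathfrak c\prod_{q\in B_1}q^{a},\qquad\text{where }\mathfrak c\ \text{ divides }\prod_{q\in Q^*}q^n.$$
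So distinct good sets give distinct fields. All of them have discriminant of norm at most $CY^{ab}$, with $C$ independent of $Y$. Take $Y=(X/C)^{1/(ab)}$. Lemma 3 gives
$$N_k(G;X)\gg(Y/\log Y)^b\gg X^{1/a}(\log X)^{-b}.\qquad∎$$

## 5. Unramified extensions: proof of Theorem C

**(a)** We use a wreath product construction that appears for $p=2$ in [KNS, §3].

Let $G$ be a $p$-group. Let $G\wr C_p=G^p\rtimes\langle s\rangle$, where $s$ shifts the coordinates cyclically. For $g\in G$ put
$$h_g=(g,1,\dots,1)\,s\,(g,1,\dots,1)^{-1}=(g,g^{-1},1,\dots,1)\,s.$$
Let $H$ be the $p$-group generated by the $h_g$, and put $H_0=H\cap G^p$. Then $H_0$ is normal of index $p$ in $H$. Each $h_g$ has order $p$ and lies outside $H_0$. The subgroup $H_0$ contains $h_gh_1^{-1}=(g,g^{-1},1,\dots,1)$, so projection to the first coordinate maps $H_0$ onto $G$.

Apply Theorem B to $H$ with the generators $h_g$. Let $L/k$ be the resulting extension and let $K=L^{H_0}$. Then $K/k$ is cyclic of degree $p$. Every inertia group of $L/k$ meets $H_0$ trivially, and the infinite places split completely. So $L/K$ is unramified, and it contains a $G$-extension of $K$.

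The primes that ramify in $K/k$ are exactly those of $\bigcup B_i$. By Lemma 3 we obtain infinitely many fields $K$. In fact we obtain $\gg X^{1/(p-1)}(\log X)^{-|H|}$ of them with relative discriminant of norm at most $X$. For $k=\mathbb Q$ and $p=2$ they are real quadratic.

Now let $G=\prod G_p$ be nilpotent. Choose a field $K_p$ as above for each $G_p$, and let $K$ be their compositum. It is cyclic of degree $\prod p$ over $k$. Since $[K:K_p]$ is prime to $p$, the unramified $G_p$-extension of $K_p$ gives an unramified $G_p$-extension of $K$. The compositum of these extensions has group $G$ over $K$.

**(b)** Put $e=\operatorname{ge}(G)$ and choose generators $g_1,\dots,g_r$ of order dividing $e$. Theorem B over $\mathbb Q$ gives a tame $G$-extension with all ramification indices dividing $e$. This answers the question.

Put $M'=rM+|\Sigma|+1$. Let $K/\mathbb Q$ be cyclic of degree $e$ with at least $M'$ totally ramified primes. Those outside $\Sigma$ do not divide $e$, so they are congruent to $1$ modulo $e$ by local class field theory. Choose $Q_1,\dots,Q_r$ among them, leaving out one such prime $\ell$. Let $L/\mathbb Q$ be the extension given by Theorem B.

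The prime $\ell$ is totally ramified in $K$ and unramified in $L$. So $K\cap L=\mathbb Q$ and $\operatorname{Gal}(LK/K)\cong G$. Each prime that ramifies in $L$ is tame, has ramification index dividing $e$ in $L$, and has ramification index $e$ in $K$. By Abhyankar's lemma, $LK/K$ is unramified at all finite primes. It is unramified at infinity because $L$ is totally real. ∎

## 6. Few ramified primes: proof of Theorem D

We now send the primes of $B_i$ to different powers of $g_i$. Suitable exponents replace the congruence (3) by an exact identity.

Let $\nu=(\nu_1,\dots,\nu_\beta)\in\mathbb Z_p^\beta$. For a nonempty sequence $\alpha=(\alpha_1,\dots,\alpha_s)$ of positive integers, put
$$E_\alpha(\nu)=\sum_{j_1<\dots<j_s}\nu_{j_1}^{\alpha_1}\cdots\nu_{j_s}^{\alpha_s},\qquad|\alpha|=\alpha_1+\dots+\alpha_s.$$

**Lemma 4.** *There is a $\nu\in\mathbb Z_p^{\beta(c)}$ with at least one unit entry such that $E_\alpha(\nu)=0$ whenever $1\le|\alpha|\le c$.*

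*Proof.* We use induction on $c$, starting with $\nu=(1)$ for $c=0$. Suppose that $\nu$ works for $c-1$.

By Davenport and Lewis [DL], a diagonal form of degree $c$ in $c^2+1$ variables has a nontrivial zero over $\mathbb Q_p$. So there are $\theta_1,\dots,\theta_{c^2+1}\in\mathbb Z_p$, at least one of them a unit, with $\sum_l\theta_l^c=0$. Let $\nu'$ be the concatenation of the vectors $\theta_l\nu$. It has length $\beta(c)$ and has a unit entry.

Let $|\alpha|\le c$. Split the sum $E_\alpha(\nu')$ according to which vector $\theta_l\nu$ each index falls in. If two or more vectors are used, the contribution has a factor $E_{\alpha'}(\nu)$ with $1\le|\alpha'|<c$, so it vanishes. Hence
$$E_\alpha(\nu')=\Bigl(\sum_l\theta_l^{|\alpha|}\Bigr)E_\alpha(\nu).$$
The first factor is zero if $|\alpha|=c$, and the second is zero if $|\alpha|<c$. ∎

**Lemma 5.** *Let $P=\langle g_1,\dots,g_r\rangle$ be a finite $p$-group of class at most $c$, and let $\nu$ be as in Lemma 4. Let $Q$, $w_1,\dots,w_t$ and $y_q$ be as in Lemma 2. There is a colouring of the subsets of $Q$ of size at most $c+1$, with the number of colours bounded in terms of $P,r,c,t$, with the following property.*

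*Let $B$ be homogeneous with all $|B_i|=\beta(c)$. Define $\varphi:F(Q)\to P$ by $\varphi(x_q)=g_i^{\nu_j}$ if $q$ is the $j$-th element of $B_i$, and $\varphi(x_q)=1$ if $q\notin B$. Then $\varphi$ is onto, it kills $w_1,\dots,w_t$, and $\varphi(y_q)\in\langle g_i\rangle$ for $q\in B_i$.*

*Proof.* The map $\varphi$ is onto because $\nu$ has a unit entry.

Let $F_r$ be free pro-$p$ on $u_1,\dots,u_r$. Let $A_m$ be the free associative $\mathbb Z/p^m$-algebra on $T_1,\dots,T_r$, modulo the monomials of degree greater than $c$. Define $\kappa_m:F_r\to A_m^\times$ by $u_i\mapsto1+T_i$.

By Magnus's theorem for free pro-$p$ groups, the decreasing open subgroups $\ker\kappa_m$ intersect in the closed lower central term $\gamma_{c+1}F_r$. By compactness, the map $F_r\to P$, $u_i\mapsto g_i$, factors through $\kappa_m(F_r)$ for some $m$. Fix such an $m$.

Expand the words $w_j$ and $y_q$ by $x_q\mapsto1+X_q$, with coefficients in $\mathbb Z/p^m$ and up to degree $c$. Colour $U$ by the coefficients of all monomials in the letters $X_{q'}$, $q'\in U$, in the expansions of the $w_j$ and of the $y_q$ with $q\in U$. As before, elements of $U$ are named by their positions. Let $B$ be homogeneous.

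Let $\psi:F(Q)\to F_r$ be defined like $\varphi$, with $u_i$ in place of $g_i$. Then $\kappa_m\psi(w)$ is obtained from the expansion of $w$ by a substitution. We put $X_q=0$ for $q\notin B$, and for the $j$-th element $q$ of $B_i$ we put
$$X_q=\sum_{h=1}^c\binom{\nu_j}{h}T_i^h.$$

Consider a monomial in the letters of $B$ that contains exactly $s\ge1$ distinct letters from some $B_l$. If the word being expanded is $y_q$ with $q\in B_i$, require $l\ne i$. Take the least such $l$. Replace these $s$ letters by any $s$ letters of $B_l$, preserving their relative order. By homogeneity, the coefficient does not change. This groups the monomials under consideration into classes on which the coefficient is constant.

Substitute into the sum of the monomials of one class, computing over $\mathbb Z_p$ up to degree $c$. The polynomial $\binom xh$ has degree $h$ and no constant term. So each coefficient of the result is a $\mathbb Q_p$-linear combination of sums $E_\alpha(\nu)$ with $1\le|\alpha|\le c$. These vanish by Lemma 4.

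For $w_j$, only the constant term survives. Thus $\kappa_m\psi(w_j)=1$, and so $\varphi(w_j)=1$.

For $y_q$ with $q\in B_i$, only the monomials in the letters of $B_i$ survive. Thus $\kappa_m\psi(y_q)=\kappa_m\psi_i(y_q)$, where $\psi_i$ agrees with $\psi$ on the generators indexed by $B_i$ and kills the others. The image of $\psi_i$ lies in the closed subgroup generated by $u_i$. Hence $\varphi(y_q)\in\langle g_i\rangle$. ∎

**Proof of Theorem D.** Take $r=d(G)$ generators of $G$. Choose $\Sigma$ that is $p$-large for all $p\mid|G|$. Choose large disjoint sets $Q_1,\dots,Q_r$ of primes outside $\Sigma$ with $Nq\equiv1\pmod{|G|}$.

For each Sylow subgroup $G_p$, take the words of Proposition 1 and the colouring of Lemma 5. By (R) there is a set $B$, homogeneous for all these colourings, with all $|B_i|=\beta(c)$. The maps $\varphi$ of Lemma 5 satisfy (2). Proposition 1 gives surjections $\rho_p:\Gamma\to G_p$ that are unramified outside $B$, including at infinity.

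Their product is a surjection onto $G$. It is tame because $B\cap\Sigma=\emptyset$, and it is ramified at no more than $|B|=\beta(c)\,d(G)$ places. ∎
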